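# Bottlenecks in high genus triangulations: Cheeger constant and small eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniform triangulation with $2n$ faces and genus $g\sim\theta n$, where $0<\theta<1/2$. Budzinski, Chapuy and Louf proved that its Cheeger constant is of order $1/\log n$. We show that it is asymptotic to $2\beta/\log n$ for an explicit constant $\beta=\beta(\theta)$. We also obtain the sharp expansion of sets of at least $k$ vertices for every $k=o(n)$, and the best expansion that can be reached by deleting $k$ vertices. Finally, we prove that the $k$-th eigenvalue of the normalized Laplacian is asymptotic to a constant times $\log^{-2}(n/k)$ in the same range, which includes the spectral gap.

## 1 Introduction and main results

Uniform triangulations of the sphere have a local limit [AS] and a scaling limit [LG, Mi], and distances in them grow polynomially with the size. The picture changes when the genus is proportional to the number of faces. Budzinski and Louf [BL] showed that the local limit is then one of Curien's hyperbolic triangulations [C]. Budzinski, Chapuy and Louf [BCL] proved that the diameter is logarithmic, and typical distances were studied further by Lions [Li].

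These objects are often compared with random hyperbolic surfaces of large genus, whose Cheeger constant stays bounded away from zero [Mir]. Triangulations do not share this property: their Cheeger constant lies between two multiples of $1/\log n$ [BCL, Theorem 4]. They do contain very large expanders, as Lions and Louf [LL] proved in answer to a question of Benjamini. The bounds of [BCL] leave open whether the rescaled Cheeger constant converges. They also do not determine the spectral gap, because Cheeger's inequality loses a square. We settle both questions.

Our triangulations are connected, oriented and rooted at an oriented edge. Loops and multiple edges are allowed. Throughout, $\theta\in(0,1/2)$ is fixed, $g_n/n\to\theta$, and $\mathbf T_n$ is uniform among triangulations of genus $g_n$ with $2n$ faces. Its vertex set $V_n$ has $n+2-2g_n$ elements. We write w.h.p. for "with probability tending to one". If $S$ is a set of vertices, $\partial S$ is the set of edges with exactly one endpoint in $S$. The Cheeger constant of a graph $G$ with vertex set $V$ is
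$$h(G)=\min\left\{\frac{|\partial S|}{|S|}:1\le |S|\le \frac{|V|}2\right\}.$$

**Theorem 1.** *We have $h(\mathbf T_n)\log n\to2\beta$ in probability, where*
$$\beta=\log\frac{(1-2u^2/3)^{3/2}}{1-u^2}$$
*and $u$ is the unique solution in $(0,1)$ of*
$$1-2\theta=\frac{(1-u^2)\tanh^{-1}(u)}{u\,(1-2u^2/3)}.$$

For instance, as $u\to0$ one finds $\theta\sim u^4/15$ and $\beta\sim u^4/6$, so that $2\beta\sim5\theta$ for small $\theta$.

Theorem 1 is the case $k=1$ of a result valid at all sublinear scales. Set
$$\Phi_n(k)=\min\left\{\frac{|\partial S|}{|S|}:S\subset V_n,\ k\le |S|\le \frac{|V_n|}2\right\}.$$

**Theorem 2.** *For any integers $1\le k_n=o(n)$, we have $\Phi_n(k_n)\log(n/k_n)\to2\beta$ in probability.*

This gives the optimal trade-off, in Benjamini's question, between the number of deleted vertices and the expansion of what remains.

**Corollary 1.** *Let $\Psi_n(k)$ be the largest Cheeger constant of a graph obtained from $\mathbf T_n$ by deleting at most $k$ vertices. For any integers $1\le k_n=o(n)$, we have $\Psi_n(k_n)\log(n/k_n)\to2\beta$ in probability.*

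We now turn to the spectrum. For a function $f$ on the vertices of a graph, write
$$\|f\|^2=\sum_x\deg(x)f(x)^2,\qquad \mathcal E(f)=\sum_{\text{edges }xy}(f(x)-f(y))^2 .$$
Let $0=\mu_0<\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $\mathcal E$ with respect to $\|\cdot\|^2$ on $\mathbf T_n$. In particular, $\mu_1$ is the spectral gap of the simple random walk.

**Theorem 3.** *There is a constant $\gamma=\gamma(\theta)\in(0,\infty)$ such that, for any integers $1\le k_n=o(n)$,*
$$\mu_{k_n}\log^2(n/k_n)\longrightarrow\gamma^2\quad\text{in probability.}$$

The constant $\gamma$ is defined in Proposition 3 in terms of planar triangulations only. We do not have a closed formula for it.

All these results reflect the same phenomenon: the worst sets are planar discs bounded by a loop. To rule out other sets we sharpen the first moment computation of [BCL]. To show that the discs are present we use a switching argument, since the available enumeration is too coarse for a second moment at logarithmic sizes. Theorem 3 needs two more ingredients. One is Virág's decomposition of a graph into islands and ocean [V]. The other is a surgery that merges many discs into one by interleaving the level sets of their eigenfunctions.

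Section 2 gathers enumerative results and some topology. Section 3 contains the two probabilistic estimates. Theorems 1 and 2 and Corollary 1 are proved in Section 4, and Theorem 3 in Section 5.

## 2 Preliminaries

### 2.1 Enumeration

Let $\mathcal T(n,g)$ be the set of triangulations of genus $g$ with $2n$ faces, and let $\tau(n,g)$ be its cardinality. Set $\lambda_c=1/(12\sqrt3)$ and
$$\lambda=\lambda(\theta)=\lambda_c\,e^{-\beta(\theta)}<\lambda_c .$$
This is the continuous function $\lambda(\theta)$ of [BL], whose parameter $h$ equals $(1-u^2)/4$. We use three known facts, all stated in [BCL, Section 2].

**(E1)** [BL, Lemma 26]. As $n\to\infty$, we have $\tau(n-1,g)/\tau(n,g)=\lambda(g/n)+o(1)$, uniformly for $g/n$ in compact subsets of $(0,1/2)$.

**(E2)** [BL, Theorem 3]. Uniformly in $0\le g\le(n+1)/2$,
$$\tau(n,g)=n^{2g}\exp\big(n\varphi(g/n)+o(n)\big).$$
Here $\varphi$ is continuous on $[0,1/2]$, we have $\varphi(0)=\log(1/\lambda_c)$, and arguments above $1/2$ are read as $1/2$. Moreover, $\varphi$ is concave on $[0,1/2]$ by [BCL, Section 2.3].

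**(E3)** The Goulden–Jackson recursion [GJ] implies $\tau(n,g)\ge n^2\,\tau(n-2,g-1)$ for $n\ge3$ and $g\ge1$.

A *pocket* is a triangulation of a disc whose boundary is a single loop. Its size $|P|$ is its number of inner vertices. A pocket of size $j$ has $2j-1$ triangles and $3j-1$ edges. There is one pocket of size $1$, which we call the *leaf*. The number $p_j$ of pockets of size $j$ satisfies $p_j\sim c\,j^{-5/2}\lambda_c^{-j}$ for some $c>0$ (see [Kr, CLG]). Hence
$$p_j\lambda^j=e^{-\beta j+o(j)}.\tag{1}$$

### 2.2 Sets of faces

Fix $T\in\mathcal T(n,g)$ with $g\ge1$. Connectivity of sets of faces always refers to the dual graph. For a set of faces $D$, let $\partial D$ be the set of edges with exactly one side in $D$. Let $\overline D$ be the surface obtained by gluing the triangles of $D$ along the edges that have both sides in $D$.

A *lobe* is a set $D$ of faces with $1\le|D|\le n$ such that both $D$ and $D^c$ are connected. Every connected, non-empty, proper set of faces $F$ satisfies one of the following alternatives.

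* **(a)** Some component of $F^c$ has more than $n$ faces. Its complement $\widehat F$ is then a lobe containing $F$, and $\partial\widehat F\subset\partial F$.
* **(b)** All components of $F^c$ are lobes. Their boundaries partition $\partial F$.

A *pocket of $T$* is a set of faces $D$ such that $\overline D$ is a pocket. It is one side of a bridge of the dual graph. Two pockets of $T$ are therefore nested, or disjoint, or together cover all the faces. The last case would make $T$ a sphere. In particular, *distinct pockets of the same size are disjoint*.

To *insert* a pocket $P$ at an oriented edge, slit the edge into a digon, draw a loop inside the digon at the origin of the edge, and fill the loop with $P$. This preserves the genus and adds $2|P|$ faces.

**Lemma 1.** *Let $g\ge1$.*

1. *Let $P$ be a pocket of size $j<n$. Insertion of $P$ at the root is a bijection from $\mathcal T(n-j,g)$ onto the unrooted triangulations of genus $g$ with $2n$ faces and a marked pocket isomorphic to $P$. Each of these marked objects has $6n$ distinct rootings.*
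2. *Let $\mathcal P$ be a set of pockets of size $j$. Inserting a pocket of size at most $j$ changes the number of pockets isomorphic to an element of $\mathcal P$ by at most $4$.*

*Proof.* Consider the triangle just outside the marked pocket. Its two other sides are distinct edges, since otherwise the surface would be a sphere. Removing this triangle and the pocket, and gluing the two sides left free, inverts the insertion. The marked loop, oriented with the pocket on its left, rules out non-trivial automorphisms. This gives the $6n$ rootings.

For the second claim, use the disjointness of pockets of size $j$. Before the insertion, at most two of them contain a face incident to the slit edge. Afterwards, at most three contain a face incident to a side of the digon, and at most one lies in the inserted pocket. All the others are common to the two triangulations. ∎

## 3 Counting lobes and pockets

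### 3.1 Narrow lobes

Given $\kappa_0>0$, a lobe $D$ is *narrow* if $|\partial D|\le\kappa_0|D|$. Let $U(m)$ be the sum of $|D|$ over the narrow lobes of $\mathbf T_n$ with $|D|\ge m$. Let $U'(m)$ be the contribution to this sum of the lobes for which $\overline D$ is not a disc.

**Proposition 1.** *For every $\beta'\in(0,\beta)$ there are $\kappa_0,c,C>0$ such that, for all large $n$ and all $m\ge1$,*
$$\mathbb E[U(m)]\le Cn\,e^{-\beta'm/2}+e^{-cn},\qquad \mathbb E[U'(m)]\le Ce^{-\beta'm/2}+e^{-cn}.$$

*Proof.* Write $g=g_n$ and take $\kappa_0\le1/2$. Let $D$ be a narrow lobe of $T\in\mathcal T(n,g)$ with $|D|=a$ and $|\partial D|=\ell$. Suppose that $\overline D$ has genus $g_1$ and $b\le\ell$ boundary components.

Close each boundary component of $\overline D$ with a cone, that is, a new vertex and one triangle per boundary edge. This gives a triangulation $T_1$. Gluing the mirror images of these cones to the corresponding free sides of $D^c$ gives a triangulation $T_2$. Topologically, $T_2$ is obtained from $T$ by replacing the interior of $\overline D$ with $b$ open discs. Thus $T_i$ has $2n_i$ faces and genus $g_i$, where
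$$n_1=\frac{a+\ell}2,\qquad n_2=n-\frac{a-\ell}2,\qquad g_1+g_2+b-1=g .$$

In each cone of $T_1$, mark an edge oriented away from the apex, and mark the corresponding edge of $T_2$. Use the first marked edges as roots. These data determine $(T,D)$ up to the root of $T$. The expected number of lobes with parameters $(a,\ell,g_1,b)$ is therefore at most
$$6n\,(36n_1n_2)^{b-1}\,\frac{\tau(n_1,g_1)\,\tau(n_2,g_2)}{\tau(n,g)}.\tag{2}$$

*Small lobes.* Let $\eta=(\beta-\beta')/6$, and suppose that $a\le\delta n$ for a small $\delta>0$. Note that $n_1\le a$ and $g-g_2\le a$. In this part of the proof, the constants $C$ depend only on $\theta$ and $\eta$.

By (E1) and (E3), we have $\tau(n,g'-1)\le Cn^{-2}\tau(n,g')$ when $g'/n$ is close to $\theta$. We first lower the genus with this bound, and then lower the size with (E1). For $\delta$ small and $n$ large, this gives
$$\frac{\tau(n_2,g_2)}{\tau(n,g)}\le (Cn^{-2})^{g_1+b-1}(\lambda e^\eta)^{(a-\ell)/2}.$$
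By continuity, $\varphi(x)\le\varphi(0)+\eta/2+Cx$. Hence (E2) gives, for all $n_1$ and $g_1$,
$$\tau(n_1,g_1)\le C\,(Cn_1^2)^{g_1}(e^\eta/\lambda_c)^{n_1}.$$
It follows that (2) is at most
$$Cn\,(Ca/n)^{2g_1+b-1}\,e^{-\beta a/2+\eta a}\,(\lambda\lambda_c)^{-\ell/2}.$$

Now fix $\delta$ with $C\delta\le1/2$, and require $(\lambda\lambda_c)^{-\kappa_0/2}\le e^\eta$. The sum of $(Ca/n)^{2g_1+b-1}$ over $(g_1,b)$ is bounded. It is $O(a/n)$ if we omit the disc term $(g_1,b)=(0,1)$. We multiply by $a$ and sum over $\ell\le\kappa_0a$ and $a\ge m$. Since $\beta/2-3\eta=\beta'/2$, this yields the first term in each of the two bounds.

*Large lobes.* If $\delta n<a\le n$, then $\delta n/2\le n_1\le n_2\le(1-\delta/4)n$. By (E2) and the concavity of $\varphi$, the quantity (2) is at most
$$\Big(\frac{n_2}n\Big)^{2g}\,36^{\ell}\exp\Big((n+\ell)\,\varphi\Big(\frac{g-b+1}{n+\ell}\Big)-n\varphi\Big(\frac gn\Big)+o(n)\Big).$$
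The first factor is at most $e^{-\delta g/2}$. Since $b\le\ell\le\kappa_0n$, the rest is at most $e^{\delta\theta n/4}$ for $\kappa_0$ small and $n$ large. There are polynomially many choices of parameters, so large lobes contribute at most $e^{-cn}$. ∎

### 3.2 Existence of pockets

The next result shows that the first moment correctly predicts which pockets appear.

**Proposition 2.** *Let $1\le j=j_n=O(\log n)$, and let $\mathcal P=\mathcal P_n$ be a non-empty set of pockets of size $j$. Let $Z(T)$ be the number of pockets of $T$ isomorphic to an element of $\mathcal P$. There is a sequence $\varepsilon_n\to0$ such that, for all $k\ge0$,*
$$\mathbb P(Z(\mathbf T_n)\le k)\le\varepsilon_n+\frac{(k+8j)\,e^{\varepsilon_nj}}{n\,|\mathcal P|\,\lambda^j}.$$

*Proof.* Let $\mathbf U_m$ be uniform in $\mathcal T(m,g_n)$. In this proof, every insertion takes place at the root and is followed by a uniform re-rooting.

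Let $X(T)$ be the number of leaves of $T$. By Lemma 1 and (E1), uniformly for $n-j\le m\le n$,
$$x_m:=\mathbb E[X(\mathbf U_m)]=6m\,\frac{\tau(m-1,g_n)}{\tau(m,g_n)}\sim6\lambda n .$$
Inserting a leaf in $\mathbf U_{n-1}$ produces the law of $\mathbf T_n$ biased by $X$. The second part of Lemma 1 then gives $\mathbb E[X(\mathbf T_n)^2]\le x_n(x_{n-1}+4)$. Hence $X(\mathbf T_n)/(6\lambda n)\to1$ in probability.

We now build two elements of $\mathcal T(n,g_n)$ from the same copy of $\mathbf U_{n-j}$. We obtain $\mathbf T'$ by inserting a uniform element of $\mathcal P$, and $\mathbf T''$ by inserting $j$ leaves one after the other. By Lemma 1,
$$Z(\mathbf T')\le Z(\mathbf T'')+8j.$$

The density of $\mathbf T'$ with respect to the law of $\mathbf T_n$ is $Z/\mathbb E[Z(\mathbf T_n)]$, where
$$\mathbb E[Z(\mathbf T_n)]=6n|\mathcal P|\,\frac{\tau(n-j,g_n)}{\tau(n,g_n)}=6n|\mathcal P|\,\lambda^je^{o(j)}.$$

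To bound the density of $\mathbf T''$, suppose that a random triangulation has density $\rho$ with respect to $\mathbf U_{m-1}$, with $\rho$ independent of the root. After the insertion of a leaf, its density at $T$ with respect to $\mathbf U_m$ is $x_m^{-1}\sum\rho(T^-)$. The sum runs over the $X(T)$ ways of obtaining a triangulation $T^-$ by undoing the insertion of a leaf. Each removal lowers $X$ by at most $4$. The density of $\mathbf T''$ at $T$ is therefore at least
$$\frac{(X(T)-4j)_+^{\,j}}{x_nx_{n-1}\cdots x_{n-j+1}}.$$
This is at least $e^{-o(j)}$ on a set that contains $\mathbf T_n$ w.h.p. Consequently,
$$\mathbb P(Z(\mathbf T_n)\le k)\le o(1)+e^{o(j)}\,\mathbb P(Z(\mathbf T'')\le k).$$
The proof is completed by the bound
$$\mathbb P(Z(\mathbf T'')\le k)\le\mathbb P(Z(\mathbf T')\le k+8j)\le\frac{k+8j}{\mathbb E[Z(\mathbf T_n)]}.\qquad∎$$

## 4 Isoperimetry

We first pass from lobes to arbitrary sets. Let $m\ge1/\kappa_0$. A lobe that is not counted in $U(m)$ satisfies $|D|\le m|\partial D|$. So, if a set of faces $F$ is covered by lobes $D_i$, then
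$$|F|\le m\sum_i|\partial D_i|+U(m).\tag{3}$$
For a set $S$ of vertices, write $\operatorname{vol}(S)$ for the sum of their degrees.

**Lemma 2.** *For every $m\ge1/\kappa_0$ and every $S\subset V_n$,*
$$\min(|S|,|S^c|)\le\frac{m+6}4\,|\partial S|+\frac{U(m)}2,$$
$$\min(\operatorname{vol}(S),\operatorname{vol}(S^c))\le\frac{3m+4}2\,|\partial S|+3U(m).$$

*Proof.* We claim that every set of faces $F$ satisfies
$$\min(|F|,|F^c|)\le m|\partial F|+U(m).\tag{4}$$
We may assume that $F$ is non-empty and proper. The boundaries of its components $F_i$ partition $\partial F$. If every $F_i$ satisfies (a), the lobes $\widehat F_i$ cover $F$. If some $F_i$ satisfies (b), the components of $F_i^c$ are lobes that cover $F^c$. In both cases (3) gives (4).

Now let $S$ be non-empty and proper, and set $\ell=|\partial S|$. Let $N_i$ be the number of faces with exactly $i$ corners in $S$. Counting the sides of the edges of $\partial S$ gives $N_1+N_2=\ell$. The set of faces with three corners in $S$ has at most $N_2$ boundary edges, and the set of faces with no corner in $S$ has at most $N_1$. Applying (4) to the one with the smaller boundary, we get
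$$\min(N_0,N_3)\le m\ell/2+U(m).\tag{5}$$

The subcomplex induced by $S$ has $|S|$ vertices, $(3N_3+N_2)/2$ edges and $N_3$ faces. It is a proper subcomplex of a connected surface. Its Euler characteristic is thus at most its number of components, which is at most $\ell$. This gives
$$|S|\le\ell+\frac{N_3+N_2}2\le\frac{N_3+3\ell}2 .$$
We also have $\operatorname{vol}(S)=3N_3+2N_2+N_1\le3N_3+2\ell$. The same bounds hold for $S^c$ with $N_0$ in place of $N_3$, and the lemma follows from (5). ∎

From now on we write $k=k_n$ and $L=\log(n/k)$, so that $L\to\infty$ and $L\le\log n$. Since $(k+8j)/n\le9je^{-L}$, Proposition 2 has the following consequence.

**(P)** *Let $\eta>0$ be fixed, and let $\mathcal P$ be a set of pockets of a common size $j=O(L)$. If $|\mathcal P|\lambda^j\ge e^{-(1-\eta)L+o(L)}$, then w.h.p. $\mathbf T_n$ has at least $k+1$ disjoint pockets isomorphic to elements of $\mathcal P$.*

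*Proof of Theorems 1 and 2.* Fix $0<\beta''<\beta'<\beta$, take $\kappa_0$ from Proposition 1, and set $m=2L/\beta''$. Then $\mathbb E[U(m)]=o(k)$. Hence, for any fixed $\eta\in(0,1)$, we have $U(m)\le2\eta k$ w.h.p. By Lemma 2, w.h.p.
$$\Phi_n(k)\ge\frac{4(1-\eta)}{m+6}\sim\frac{2(1-\eta)\beta''}{L}.$$

For the upper bound, let $j=\lfloor(1-\eta)L/\beta\rfloor$. Take any pocket of size $j-1$, surround it with a loop based at a new vertex, and join the new vertex to the old boundary vertex by two edges that cut the annulus into two triangles. We obtain $p_{j-1}$ distinct pockets of size $j$. In each of them, exactly two edges leave the set of inner vertices.

By (1) and (P), w.h.p. $\mathbf T_n$ has $k+1$ disjoint pockets of this form. The inner vertices of $\lceil k/j\rceil$ of them form a set $S$ with $k\le|S|\le k+j=o(n)$ and $|\partial S|/|S|=2/j$. Letting $\eta\to0$ and $\beta''\to\beta$ proves Theorem 2. Theorem 1 is the case $k=1$. ∎

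Write $e(S,S')$ for the number of edges between two disjoint sets of vertices. If $S$ and $A$ are disjoint, then
$$|\partial(A\cup S)|-|\partial A|=e\big(S,(A\cup S)^c\big)-e(S,A).\tag{6}$$

*Proof of Corollary 1.* After the deletion of at most $k$ vertices, one of the $k+1$ pockets above still has all its inner vertices. Hence $\Psi_n(k)\le2/j$ w.h.p.

For the lower bound, let $\kappa=2(1-\eta)\beta/L$. Choose $A\subset V_n$ maximizing $\kappa|A|-|\partial A|$ subject to $|A|\le2|V_n|/3$. Comparison with the empty set gives $|\partial A|\le\kappa|A|$. By Theorem 2, w.h.p. this excludes $k\le|A|\le|V_n|/2$.

If $|A|>|V_n|/2$, then $|V_n|/3\le|A^c|\le|V_n|/2$ and $|\partial A^c|/|A^c|\le4\beta/L$. This is excluded w.h.p. by Theorem 2 applied to $\lceil ne^{-L/3}\rceil$. Thus $|A|<k$ w.h.p.

Let $S\subset A^c$ satisfy $|S|\le|A^c|/2$. Then $|A\cup S|\le2|V_n|/3$. The maximality of $A$ and (6) give $e(S,(A\cup S)^c)\ge\kappa|S|$. So the graph induced on $A^c$ has Cheeger constant at least $\kappa$. ∎

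## 5 Small eigenvalues

### 5.1 The weight of slow pockets

For a triangulated disc $\Delta$, let $\sigma(\Delta)$ be the maximum of $\|f\|^2/\mathcal E(f)$ over non-zero functions that vanish on the boundary. We set $\sigma(\Delta)=0$ if there is no inner vertex. Define
$$W(t)=\sum_{P\text{ pocket}}\lambda^{|P|}\,\mathbf 1_{\{\sigma(P)\ge t^2\}}.$$

**Proposition 3.** *The limit $\gamma=\lim_{t\to\infty}-t^{-1}\log W(t)$ exists, and*
$$\beta/\sqrt6\le\gamma\le\sqrt6\,\log(1/\lambda).$$

We start with rough bounds. The inner vertices of a pocket $P$ have volume at most $6|P|$. If $f$ vanishes on the boundary, the Cauchy–Schwarz inequality along a path gives
$$\max f^2\le|P|\,\mathcal E(f).\tag{7}$$
Hence $\sigma(P)\le6|P|^2$.

In the other direction, surround the leaf with $j-1$ successive annuli of two triangles, as in Section 4. Testing with the distance to the boundary shows that this pocket has $\sigma\ge(j^3/3)/(2j)=j^2/6$. Together with (1), these bounds give
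$$\lambda^{\lceil\sqrt6\,t\rceil}\le W(t)\le e^{-\beta t/\sqrt6+o(t)}.\tag{8}$$
By (1) and (8), we can fix $K\ge1$ such that, for all large $t$, pockets of size at most $Kt$ contribute at least half of $W(t)$.

**Lemma 3.** *For every $\varepsilon\in(0,1/3)$ there is a constant $C$ such that, for all large $t$ and all integers $M\ge1$,*
$$W\big((1-3\varepsilon)Mt\big)\ge\big(t^{-C}\,W(t)\big)^M .$$

*Proof.* Set $J=\lceil24K^2/\varepsilon\rceil$ and $\rho=\varepsilon/(2J)$. The constants below, and the threshold on $t$, depend on $\theta$, $K$ and $\varepsilon$ but not on $M$.

*Cutting one pocket.* Let $P$ be a pocket with $|P|\le Kt$ and $\sigma(P)\ge t^2$. Fix a maximizer $f\ge0$ with $\max f=1$. By (7),
$$\|f\|^2\ge t^2\mathcal E(f)\ge t/K,\qquad \mathcal E(f)\le\|f\|^2/t^2\le6K/t.\tag{9}$$
For large $t$, the function $f$ therefore varies by at most $\rho$ along each edge. Moreover,
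$$\int_0^1|\partial\{f>s\}|\,ds=\sum_{\text{edges }xy}|f(x)-f(y)|\le\sqrt{3Kt\cdot6K/t}\le5K .$$
For $1\le j\le J$, we can thus choose a level $s_j\in((j-\varepsilon)/J,\,j/J)$ that is not a value of $f$ and is crossed by at most $5KJ/\varepsilon$ edges. Set $s_0=0$ and $s_{J+1}=\infty$.

Delete the edges that cross one of the levels $s_1,\dots,s_J$. There are at most $C_1=5KJ^2/\varepsilon$ of them. What remains is a collection of at most $C_1+1$ planar maps, which we call *blocks*. A block has *height* $j$ if $s_j\le f<s_{j+1}$ on it.

To describe the faces of the blocks, view $P$ on the sphere. Extend $f$ affinely on each triangle, and by $0$ on the external face. The sets $\{f=s_j\}$, for $1\le j\le J$, form at most $C_1$ disjoint simple closed curves. Each complementary region contains exactly one block. The faces of this block are the faces of $P$ contained in the region, together with one face for each curve bounding the region.

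Call the latter faces, as well as the external face, *holes*. There are at most $2C_1+1$ holes, and their total degree is at most $C_1+1$. Every block has a hole. (An isolated vertex has a single hole, of degree $0$, with one corner.) On the boundary of a hole coming from level $s_j$ we have $|f-s_j|\le\rho$. We regard the external face as coming from level $s_0$.

Follow a path from the boundary of $P$ to a maximum of $f$. This shows that, for each $0\le j<J$, some block of height $j$ has both a hole from level $s_j$ and a hole from level $s_{j+1}$. Select one such block and call it *active*. Choose an entry corner in the first hole and an exit corner in the second. On this block, define
$$\psi=\min\left(1,\ \frac{(f-s_j-\rho)_+}{s_{j+1}-s_j-2\rho}\right).$$
The denominator is at least $(1-2\varepsilon)/J$. The function $\psi$ is constant around each hole. It equals $0$ at the entry and $1$ at the exit. In every other block, choose any corner of a hole as both entry and exit.

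*Merging $M$ pockets.* Cut $P_1,\dots,P_M$ in this way, using functions $f_1,\dots,f_M$. List all their blocks by increasing height and, at a given height, by increasing index of the pocket. Put a new loop at the head of the list. Its outer side is the external face, and its inner side is a hole containing its exit corner.

Link the exit of each item to the entry of the next by a new edge. This gives a planar map. In every face arising from holes, add a vertex joined to all the corners. The result is a pocket $P^*$ with
$$|P^*|\le\sum_i|P_i|+CM .$$

Define a function $f^*$ on $P^*$ as follows. On a block preceded by $r$ active blocks, it equals $(r+\psi)/J$ if the block is active and $r/J$ otherwise. It vanishes at the boundary vertex. It is then constant around every face arising from holes, and we give this value to the added vertex. No new edge carries energy, so
$$\mathcal E(f^*)\le(1-2\varepsilon)^{-2}\sum_i\mathcal E(f_i).$$

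On a block of $P_i$ of height $j$, we have $f^*\ge Mj/J\ge M(f_i-1/J)_+$. Also $(f_i-1/J)_+^2\ge f_i^2-2/J$, and the vertices of $P_i$ have lost at most $2C_1$ in total degree. By (9) and the choice of $J$, for large $t$,
$$\|f^*\|^2\ge M^2\sum_i\Big(\|f_i\|^2-\frac{12Kt}J-2C_1\Big)\ge(1-\varepsilon)M^2\sum_i\|f_i\|^2 .$$
It follows that $\sigma(P^*)\ge(1-3\varepsilon)^2M^2t^2$.

*Counting preimages.* The sequence $(P_1,\dots,P_M)$ can be recovered from $P^*$ in three steps.

1. Specify the added vertices and the linking edges. These are subsets of size at most $CM$ in sets of size at most $CMt$, so there are at most $(et)^{2CM}$ choices. This recovers the ordered list of blocks.
2. Specify where the pair (height, index of the pocket) changes along the list. There are at most $2^{CM}$ choices. Every pocket has blocks of every height, so this assigns each block to its pocket.
3. For each pocket, restore at most $C_1$ edges and specify the external face. There are at most $t^{C}$ choices per pocket.

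After enlarging $C$, each $P^*$ has at most $t^{CM}$ preimages. Summing over $(P_1,\dots,P_M)$ gives
$$t^{CM}\,W\big((1-3\varepsilon)Mt\big)\ge\big(\lambda^CW(t)/2\big)^M,$$
which proves the lemma. ∎

*Proof of Proposition 3.* Since $W$ is non-increasing, Lemma 3 gives, for every large $t$,
$$\limsup_{s\to\infty}\frac{-\log W(s)}s\le\frac{-\log W(t)+C\log t}{(1-3\varepsilon)\,t}.$$
Take the lower limit as $t\to\infty$, and then let $\varepsilon\to0$. This shows that the limit exists. The bounds on $\gamma$ come from (8). ∎

### 5.2 Proof of Theorem 3

Fix $\eta\in(0,1)$, and recall that $L=\log(n/k)$.

*Upper bound.* Let $t=(1-\eta)L/\gamma$. For some $j\le Kt$, the set $\mathcal P$ of pockets of size $j$ with $\sigma\ge t^2$ satisfies
$$|\mathcal P|\lambda^j\ge\frac{W(t)}{2Kt}=e^{-(1-\eta)L+o(L)} .$$
By (P), w.h.p. $\mathbf T_n$ has $k+1$ disjoint pockets from $\mathcal P$. Extend their maximizers by zero. These functions have disjoint supports, and no edge meets two of the supports. Every $f$ in their span thus satisfies $\mathcal E(f)\le t^{-2}\|f\|^2$. By the min–max principle, $\mu_k\le t^{-2}$.

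*Lower bound.* Now let $t=(1+\eta)L/\gamma$. Fix a large constant $R$ and set $\kappa=R/L$. We apply Proposition 1 with $\beta'=3\beta/4$.

Following [V], choose $A\subset V_n$ maximizing $\kappa\operatorname{vol}(A)-|\partial A|$ subject to $\operatorname{vol}(A)\le4n$. Call the components of $A$ *islands*. Every island $S$ satisfies $|\partial S|\le\kappa\operatorname{vol}(S)$, since otherwise removing it would increase the maximized quantity. In particular, $|\partial A|\le4Rn/L$.

*Step 1: islands lie in narrow lobes.* Take $m=\sqrt L$. Then $m|\partial A|=o(n)$ and $\mathbb E[U(m)]=o(n)$. The total volume is $6n$, so Lemma 2 shows that $\operatorname{vol}(A)\le n$ w.h.p.

For an island $S$, let $F$ be the set of faces with a corner in $S$. This set is connected, and it satisfies
$$\operatorname{vol}(S)/3\le|F|\le n,\qquad|\partial F|\le|\partial S|.$$
Alternative (b) and (3) would give $n\le m|\partial A|+U(m)$, which fails w.h.p. So, w.h.p., every island $S$ consists of inner vertices of the lobe $D_S=\widehat F$, and
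$$\operatorname{vol}(S)\le3|D_S|,\qquad 1\le|\partial D_S|\le3\kappa|D_S| .$$
In particular, $D_S$ is narrow and has at least $L/(3R)$ faces.

*Step 2: few islands are exceptional.* Call $S$ *regular* if $\overline{D_S}$ is a disc, $|D_S|<4L/\beta$ and $\sigma(\overline{D_S})<t^2$. Call it *exceptional* otherwise. We claim that w.h.p. the exceptional islands contain fewer than $k$ vertices in total.

The lobes that violate one of the first two conditions are controlled by Proposition 1:
$$\mathbb E\big[U'(L/(3R))+U(4L/\beta)\big]\le Cne^{-3L/2}+o(1)=o(k).$$

It remains to count narrow lobes isomorphic to a disc $\Delta$ with $a<4L/\beta$ faces, perimeter $\ell\le12R/\beta$ and $\sigma(\Delta)\ge t^2$. For a given $\Delta$, the triangulation $T_1$ in the derivation of (2) is fixed. The expected number of such lobes is therefore at most
$$6n\,\frac{\tau(n-(a-\ell)/2,\,g_n)}{\tau(n,g_n)}=n\,\lambda^{(a-\ell)/2}e^{o(L)} .$$

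Surround $\Delta$ with a loop based at a new vertex, and triangulate the annulus with $\ell+1$ edges issued from that vertex. This gives a pocket $P$ of size $(a+\ell+2)/2$ with $\sigma(P)\ge\sigma(\Delta)$. The pocket determines $\Delta$, which consists of the faces not incident to the new vertex. Since $\ell$ is bounded, the expected total size of all these lobes is at most
$$n\,e^{o(L)}\,W(t)=n\,e^{-(1+\eta)L+o(L)}=o(k).$$
A lobe $D$ has at most $3|D|$ vertices, so Markov's inequality proves the claim.

*Step 3: a Poincaré inequality.* Let $f\ge0$ vanish on the exceptional islands and have a support of volume at most $3n$. For $s\ge0$, set $Y_s=\{f^2>s\}\setminus A$. Then $\operatorname{vol}(A\cup Y_s)\le4n$. The maximality of $A$ and (6) give
$$\kappa\operatorname{vol}(Y_s)+e(Y_s,A)\le e\big(Y_s,(A\cup Y_s)^c\big).$$
Set
$$I=\sum_{x\notin A}\deg(x)f(x)^2,\qquad B=\sum_{x\notin A}e(\{x\},A)f(x)^2 .$$
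Integrating over $s$ and using the Cauchy–Schwarz inequality, we obtain
$$\kappa I+B\le\sum_{\text{edges }xy\subset A^c}|f(x)^2-f(y)^2|\le\sqrt{2I\,\mathcal E(f)} .$$
Hence
$$I\le\frac{2\,\mathcal E(f)}{\kappa^2},\qquad B\le\frac{\mathcal E(f)}{2\kappa}.\tag{10}$$

For a regular island $S$, let $c_S$ be the maximum of $f$ over the vertices outside $S$ that are adjacent to $S$. These vertices are not in $A$, so $\sum_Sc_S^2\le B$. Let
$$v=\sum_{S\text{ regular}}(f-c_S)_+\mathbf 1_S .$$
The energy of the term indexed by $S$ is at most the energy of $f$ on the edges that meet $S$. No edge meets two islands, so regularity gives $\|v\|^2\le t^2\mathcal E(f)$.

On a regular island we have $0\le f-v\le c_S$ and $\operatorname{vol}(S)\le12L/\beta$. Hence $\|f-v\|^2\le I+12LB/\beta$. With (10), this gives
$$\|f\|\le\Lambda L\sqrt{\mathcal E(f)},\qquad\text{where }\ \Lambda=\frac{1+\eta}\gamma+\sqrt{\frac2{R^2}+\frac6{\beta R}} .\tag{11}$$

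*Step 4: conclusion.* Consider the span of the eigenfunctions associated with $\mu_0,\dots,\mu_k$. By Step 2, the functions in this span that vanish on the exceptional islands form a space of dimension at least $2$.

List the values of a function in increasing order, repeating the value at $x$ exactly $\deg(x)$ times. Define its median as the average of the two middle terms. The median is odd and continuous, so it vanishes at some non-zero $f$ in our space. Both $f_+$ and $f_-$ then have supports of volume at most $3n$, and so satisfy (11). Since $\mathcal E(f_+)+\mathcal E(f_-)\le\mathcal E(f)$, we get, w.h.p.,
$$\mu_k\ge\frac{\mathcal E(f)}{\|f\|^2}\ge\frac1{\Lambda^2L^2}.$$
Letting $R\to\infty$ and $\eta\to0$ completes the proof. ∎

## References

[AS] O. Angel and O. Schramm. Uniform infinite planar triangulations. *Comm. Math. Phys.* 241 (2003).

[BCL] T. Budzinski, G. Chapuy and B. Louf. Distances and isoperimetric inequalities in random triangulations of high genus. arXiv:2311.04005.

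[BL] T. Budzinski and B. Louf. Local limits of uniform triangulations in high genus. *Invent. Math.* 223 (2021).

[C] N. Curien. Planar stochastic hyperbolic triangulations. *Probab. Theory Related Fields* 165 (2016).

[CLG] N. Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. *Ann. Sci. Éc. Norm. Supér.* 52 (2019).

[GJ] I. P. Goulden and D. M. Jackson. The KP hierarchy, branched covers, and triangulations. *Adv. Math.* 219 (2008).

[Kr] M. Krikun. Explicit enumeration of triangulations with multiple boundaries. *Electron. J. Combin.* 14 (2007).

[LG] J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41 (2013).

[Li] T. Lions. Typical distances in high-genus triangulations. arXiv:2606.27357.

[LL] T. Lions and B. Louf. Large expander subgraphs in high genus triangulations. arXiv:2602.14984.

[Mi] G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210 (2013).

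[Mir] M. Mirzakhani. Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus. *J. Differential Geom.* 94 (2013).

[V] B. Virág. Anchored expansion and random walk. *Geom. Funct. Anal.* 10 (2000).
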